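\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\gess}{\gamma_{\mathrm{ess}}}
\newcommand{\gcl}{\gamma_{\mathrm{cl}}}

\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{rem}{Remark}

\title[Convex obstacles without exponential energy decay]{Convex obstacles in 3D without exponential local energy decay, and optimality of the pressure bound}
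\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study scattering by uniformly convex obstacles in $\R^3$ under the no-eclipse condition. We construct ten such obstacles, smooth except for an edge on two of them, outside which rays escape exponentially fast but waves of frequency $\lambda$ survive for a time $\lambda^{1/4}$. There is then no resonance-free strip with polynomial resolvent bounds, and the local energy does not decay exponentially, whatever the loss of derivatives. Rounding the edges gives smooth obstacles for which Ikawa's pressure bound on the spectral gap is sharp up to an arbitrarily small error. Their gap can be an arbitrarily small fraction of the classical escape rate.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spectral gap and resolvent estimates.}

Consider finitely many bounded open convex sets in $\R^3$ with disjoint closures, and let $\Omega$ be the complement of these closures. We always assume Ikawa's \emph{no-eclipse condition}: the convex hull of two closed obstacles never meets a third one. We call a body \emph{smooth and strictly convex} if its boundary is $C^\infty$ with positive principal curvatures.

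Let $R(\lambda)=(-\Delta_\Omega-\lambda^2)^{-1}$, $\im\lambda>0$, be the Dirichlet resolvent, and let $\chi\in C_c^\infty(\R^3)$ equal one near the obstacles. Then $\chi R(\lambda)\chi$ extends meromorphically to $\C$ (\cite{DZ}, Chapter 4), and its poles are the \emph{resonances}. The \emph{essential spectral gap} is
\[
\gess=\sup\{\gamma:\ \text{there are finitely many resonances in }\{\im\lambda>-\gamma\}\}.
\]
For smooth strictly convex obstacles, the \emph{pressure} $P(s)$ is the abscissa of convergence in $p$ of the series $\sum|\det(I-\mathcal P)|^{-s}e^{-p\tau}$. The sum runs over the periodic rays, $\tau$ is the length and $\mathcal P$ the linearized Poincar\'e map. The \emph{classical escape rate} is $\gcl=-P(1)>0$. The starting point of the subject is the following result (\cite{Ik88}; see also \cite{PS10}, Theorem 1, and \cite{NZ09}).

\begin{thm}[Ikawa]\label{Thm1}
If the obstacles are smooth and strictly convex and $P(1/2)<0$, then $\gess\geq -P(1/2)$.
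\end{thm}

This bound ignores the interference between different rays, and later work has aimed to go beyond it. Petkov and Stoyanov \cite{PS10} improved it strictly in the plane, and in higher dimension under extra hypotheses. Using the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD18}, Vacossin removed the condition $P(1/2)<0$ in the plane \cite{Va24}. He then obtained polynomial resolvent bounds in a strip, and the bound $O(\log\lambda/\lambda)$ on the real line \cite{Va22}. Two expectations guide this work. One is that hyperbolicity of the trapped rays is enough to produce a gap (\cite{Zw17}, Conjecture 3). The other is that interference brings the gap to the value $\gcl/2$, as conjectured by Jakobson and Naud for hyperbolic surfaces \cite{JN12} (see \cite{LSZ} for numerics with discs).

We show that in dimension 3, convex obstacles can make the interference completely constructive. At the threshold of Theorem \ref{Thm1}, the waves are then trapped for a polynomially long time.

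\begin{thm}\label{Thm2}
There is a no-eclipse family of ten obstacles in $\R^3$ with the following properties. Eight of them are smooth and strictly convex, and each of the other two is the intersection of two smooth strictly convex bodies. Moreover:
\begin{enumerate}
\item[(i)] Rays escape exponentially fast. For every $R$, the set of $(x,\xi)\in\Omega\times\mathbb S^2$ whose ray stays in $B(0,R)$ during the times $[0,t]$ has measure $O(e^{-t/2})$.
\item[(ii)] For every large $\lambda\in2\pi\N$ there is $v_\lambda\in H^2(\Omega)\cap H^1_0(\Omega)$, supported in a fixed ball, with
\begin{equation}\label{quasimode}
\|v_\lambda\|_{L^2}=1,\qquad \|(-\Delta-\lambda^2)v_\lambda\|_{L^2}\leq C\lambda^{3/4}.
\end{equation}
If $\chi=1$ on this ball, then $\|\chi R(\lambda)\chi\|_{L^2\to L^2}\geq C^{-1}\lambda^{-3/4}$ for these $\lambda$.
\end{enumerate}
\end{thm}

When the edges are rounded, we can locate resonances.

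\begin{thm}\label{Thm3}
Let $0<\varepsilon<\alpha$. There is a no-eclipse family of ten smooth strictly convex obstacles in $\R^3$ such that
\[
\alpha-\varepsilon\leq -P(1/2)\leq\gess\leq\alpha+\varepsilon,\qquad |\gcl-(2\alpha+\log 2)|\leq\varepsilon .
\]
\end{thm}

Thus Theorem \ref{Thm1} cannot be improved by any constant factor. The ratio $\gess/\gcl$ comes arbitrarily close to every number in $[0,1/2]$. In particular the value $\gcl/2$ is not valid for all convex obstacles in $\R^3$, and the gap has no positive lower bound in terms of $\gcl$.

\begin{rem}
The edges in Theorem \ref{Thm2} are used in an essential way, so it is not a counterexample to \cite[Conjecture 3]{Zw17}, which concerns smooth flows. It shows that the conjecture does not extend to piecewise smooth dispersing billiards. We also do not prove that the resonances of this example converge to the real axis. What we rule out is a resonance-free strip with a polynomial resolvent bound, which is what the applications require.
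\end{rem}

\subsection{Applications.}

\subsubsection*{Resolvent estimates in strips.}
By the semiclassical maximum principle (\cite{Bu04}, Lemma 4.7), a polynomial bound in a strip implies $\|\chi R(\lambda)\chi\|=O(\log\lambda/\lambda)$ on the real line. Theorem \ref{Thm2} therefore gives:

\begin{cor}
Let $\Omega$ and $\chi$ be as in Theorem \ref{Thm2}. There is no region $\{\re\lambda>\lambda_0,\ |\im\lambda|<\gamma\}$, with $\gamma>0$, in which $\chi R(\lambda)\chi$ is holomorphic and polynomially bounded.
\end{cor}

\subsubsection*{Decay of the local energy for the wave equation.}
Under the hypotheses of Theorem \ref{Thm1}, the local energy decays exponentially with a loss of derivatives \cite{Ik88}. For the obstacles of Theorem \ref{Thm2}, the decay is at best polynomial. We write $H=\sqrt{-\Delta_\Omega}$.

\begin{thm}\label{Thm4}
Let $\Omega$ be as in Theorem \ref{Thm2}, let $l\in\N$ and let $R$ be large. There is $c>0$ such that for every $t\geq1$, some nonzero $u_0\in\Dom(H^{l+1})$ supported in $B(0,R)$ gives a solution $u(t)=\cos(tH)u_0$ with
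\[
\int_{B(0,R)\cap\Omega}|\nabla u(t)|^2+|\partial_tu(t)|^2\ \geq\ c\,t^{-8l}\,\|u_0\|^2_{\Dom(H^{l+1})}.
\]
\end{thm}

\subsubsection*{Method and related work.}
We arrange convex mirrors which send a saddle-shaped wave front exactly back to itself, and which act on its rays as the baker's map. One edge cuts the beam in two, and the other one joins the halves. A constant amplitude is then reproduced after each round trip, except for diffraction by the edges. The front must have both an expanding and a contracting direction, which is why we need dimension 3.

Invariant Lagrangians are a known source of concentration in model problems: see \cite{Ke10} for linear maps of the torus, the example of orthogonal lines in \cite[Section 6]{Dy19}, and \cite{FRS} for transfer operators seen as quantum maps. For open baker's maps, \cite{DJ17} gives fractal uncertainty exponents close to the pressure bound. A different optical realization of the baker's map was proposed in \cite{HKO}. The realization of a given map between rays by mirrors, with no convexity constraint, is studied in \cite{PTT}. The examples of \cite{Ik85} of convex obstacles without a gap rely on vanishing curvature, whereas here the curvature is bounded below. Producing resonances from a large trace is classical, see for instance \cite{JN12}.

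\subsubsection*{Organization of the paper.}
The obstacles are built in Section \ref{S2}. Theorems \ref{Thm2}, \ref{Thm3} and \ref{Thm4} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}. Appendix \ref{App} contains the semiclassical expansion used in Section \ref{S4}.

\section{Construction of the obstacles}\label{S2}

The construction has two parameters: an expansion factor $\mu\geq2$, which is fixed, and the width $w>0$ of the beam, which is small. In this section, constants may depend on $\mu$ but not on $w$.

\subsection{Beams and mirrors.}
A \emph{beam} is a real analytic map $X(a,t)=X(a,0)+te(a)$, defined for $a$ near $0\in\R^2$ and $t\in\R$, with $|e|=1$ and $e\cdot\partial_aX=0$. Where $\partial_aX$ has rank two, the function $\varphi$ defined by $\varphi(X(a,t))=t$ satisfies $\nabla\varphi=e$. Its Hessian $Q$ is the curvature of the wave front. It vanishes on $e$ and satisfies $\partial_ae=Q\,\partial_aX$.

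An analytic function $s(a)$ defines a \emph{mirror} $Z(a)=X(a,s(a))$. Let $S$ be the orthogonal symmetry with respect to its tangent plane, and let $e'=Se$. Then $e$ and $e'$ are the two unit solutions of
\begin{equation}\label{snell}
e'\cdot\partial_aZ=\nabla s .
\end{equation}
Hence $X'(a,t)=Z(a)+(t-s(a))e'(a)$ is again a beam. We call it the \emph{reflection} of $X$; conversely $X$ is the reflection of $X'$. On the mirror,
\begin{equation}\label{mirror}
\partial_aX'=S\,\partial_aX,\qquad Q'-Q=|e'-e|\,\II\quad\text{on the tangent plane}.
\end{equation}
The first identity holds because $S$ fixes $\partial_aZ$, and the second because the mirror is $\{\varphi'=\varphi\}$. Here $\II$ is the second fundamental form. It is positive when the mirror bounds a convex body with outer normal $(e'-e)/|e'-e|$.

\subsection{Two hexagons.}
For a large $\ell$, consider the hexagon with vertices
\[
V_0=V_6=(0,0,0),\quad V_1=(0,0,1),\quad V_2=(\ell,0,2),\quad V_3=(\ell,0,3),\quad V_4=(0,\ell,2),\quad V_5=(0,\ell,3),
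\]
and its image under the rotation $\iota(x,y,z)=(-x,-y,z)$. The two hexagons share the side $V_0V_1$ and have ten vertices in all. Let $e_j$ be the direction of $V_jV_{j+1}$ and let $\nu_j=(e_j-e_{j-1})/|e_j-e_{j-1}|$, with $e_6=e_0$. Since $e_0=e_2=e_4$ is the upward vertical vector,
\begin{equation}\label{pairs}
\nu_2=-\nu_1,\qquad\nu_4=-\nu_3,\qquad\nu_6=-\nu_5 .
\end{equation}
We call $\nu_j$ an \emph{active normal} at $V_j$, and $\iota\nu_j$ an active normal at $\iota V_j$. There are two active normals at $V_0$ and at $V_1$, and one at each other vertex.

A \emph{turn} at $V$ is a triple of vertices $(V',V,V'')$ with $V',V''\neq V$. Its \emph{bisector} is the direction of $u'+u''$, where $u',u''$ are the unit vectors from $V$ to $V',V''$. The turn is \emph{regular} if it consists of three consecutive vertices of one hexagon, in either order. Its bisector is then an active normal.

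\begin{lem}\label{Lem_hex}
If $\ell$ is large, no three vertices are collinear, and the bisector of an irregular turn at $V$ is not an active normal at $V$.
\end{lem}

\begin{proof}
The vertices lie in pairs on five vertical lines. Three collinear vertices would lie on the axis and on two opposite lines. The one on the axis would be the midpoint of the other two, and its height is too small for that.

As $\ell\to\infty$, the active normals make an angle tending to $\pi/4$ with the vertical. Suppose that neither $u'$ nor $u''$ is vertical. Then both tend to horizontal vectors. If the limits are not opposite, the bisector tends to a horizontal vector. If they are opposite, $V$ is on the axis, and $u'+u''$ has horizontal part $O(\ell^{-2})$ and vertical part at least $\ell^{-1}$. The bisector then tends to the vertical. In both cases it is not active.

Suppose now that $u'$ is vertical and that the bisector is active. This determines $V'$, then $u''$, and then $V''$, since no three vertices are collinear. Each regular turn contains a vertical side, so we have found the regular turn with this bisector.
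\end{proof}

We fix such an $\ell$ and dilate the figure so that each hexagon has \emph{perimeter $1$}. Let $t_j$ be the arclength from $V_0$ to $V_j$, so that $t_0=0$ and $t_6=1$, and let $t_7=1+t_1$.

\subsection{Mirrors which realize the baker's map.}
Let $Y(t)=\diag(y_1(t),y_2(t))$ be affine on each $[t_j,t_{j+1}]$, with
\[
Y(t_j)=\diag(\mu^{t_j},\mu^{-t_j}).
\]
Both $\mu^{t}$ and $\mu^{-t}$ are strictly convex, so $Y'Y^{-1}$ has a positive definite jump at each of $t_1,\dots,t_6$.

Let $X_0$ be the upward beam which is normal, at $t=0$, to the paraboloid
\[
a\mapsto\big(a_1,\ a_2,\ -\tfrac12(y_1'(0)a_1^2+y_2'(0)a_2^2)\big).
\]
It satisfies $\iota X_0(-a,t)=X_0(a,t)$. For $t$ near $[0,t_1]$ and small $a$, its $x$ and $y$ coordinates are $a_1$ and $a_2$ multiplied by factors bounded above and below by positive constants.

Let $E_0:\R^2\to e_0^\perp$ be the frame given by the $x$ and $y$ axes. Let $E_j=S_jE_{j-1}$, where $S_j$ is the symmetry with respect to $\nu_j^\perp$. By (\ref{pairs}), $E_6=E_0$. There is a unique form $\II_j>0$ on $\nu_j^\perp$ for which (\ref{mirror}) produces, in the frames $E_{j-1}$ and $E_j$, the jump of $Y'Y^{-1}$ at $t_j$. Let $\Sigma_j^0$ be the paraboloid with vertex $V_j$, normal $\nu_j$ and second fundamental form $\II_j$. The jumps are diagonal, $\nu_1$ lies in the plane $y=0$, and $\nu_6$ lies in the plane $x=0$. Hence
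\begin{equation}\label{even}
\Sigma_1^0\text{ is invariant under }y\mapsto-y,\qquad \Sigma_6^0\text{ is invariant under }x\mapsto-x .
\end{equation}
Let $X_j^0$ be the beams obtained by reflecting $X_0$ successively in $\Sigma_1^0,\dots,\Sigma_6^0$. By (\ref{mirror}),
\begin{equation}\label{linear}
\partial_aX_j^0(0,t)=E_jY(t),\qquad t_j\leq t\leq t_{j+1}.
\end{equation}
We now define the area preserving map
\[
B(a)=\Big(\mu a_1-(\mu-1)w,\ \frac{a_2+(\mu-1)w}{\mu}\Big).
\]
Since $E_6=E_0$, (\ref{linear}) shows that for $w=0$,
\begin{equation}\label{approx}
X_6^0(a,t)=X_0(Ba,t-1)+O(|a|^2).
\end{equation}
The next proposition makes this identity exact by correcting three mirrors.

\begin{prop}\label{Prop_mirrors}
There are beams $X_1,\dots,X_6$ and mirrors $\Sigma_1,\dots,\Sigma_6$, given by functions $s_j$ and analytic in $(a,w)$ near $(0,0)$, such that $X_j$ is the reflection of $X_{j-1}$ in $\Sigma_j$ and
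\begin{equation}\label{exact}
X_6(a,t)=X_0(Ba,t-1).
\end{equation}
For $j=1,2,6$, $\Sigma_j$ is a part of $\Sigma_j^0$. When $w=0$, every $\Sigma_j$ passes through $V_j$ with normal $\nu_j$ and second fundamental form $\II_j$, and (\ref{linear}) holds for $X_j$.
\end{prop}

\begin{proof}
Set $X_1=X_1^0$ and $X_2=X_2^0$. Define $X_6$ by (\ref{exact}), and let $X_5$ be its reflection in $\Sigma_6^0$. For unknown functions $s_3,s_5$, let $X_3$ be the reflection of $X_2$ in the mirror $s_3$, and $X_4$ the reflection of $X_5$ in the mirror $s_5$. We denote their directions by $e_3(a)$ and $e_4(a)$. We look for $s_3,s_4,s_5$ such that $X_3(a,s_4)=X_4(a,s_4)$, that is,
\begin{equation}\label{system}
X_2(a,s_3)+(s_4-s_3)e_3-X_5(a,s_5)+(s_5-s_4)e_4=0 .
\end{equation}
If this holds, both $e_3$ and $e_4$ satisfy (\ref{snell}) for the mirror $s_4$, so $X_4$ is the reflection of $X_3$ in it. The left side of (\ref{system}) is an analytic function of $(a,w,s_3,s_4,s_5,\nabla s_3,\nabla s_5)$.

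\emph{An approximate solution.} For $w=0$, let $s_3^0,s_4^0,s_5^0$ be the times at which $X_2,X_3^0,X_5$ meet $\Sigma_3^0,\Sigma_4^0,\Sigma_5^0$. Reflection in a fixed surface is a smooth map on parametrized lines. By (\ref{approx}), the reflection of $X_5$ in $\Sigma_5^0$ is therefore $X_4^0+O(|a|^2)$. So $(s_3^0,s_4^0,s_5^0)$ solves (\ref{system}) up to $O(|a|^2)$.

\emph{A noncharacteristic direction.} We differentiate (\ref{system}) at this approximate solution and at $a=0$. The derivative in $s_4$ is $e_3-e_4$. If $\nabla s_3$ varies by $\xi$, then (\ref{snell}) gives $\delta e_3\cdot\partial_aZ=(1-e_2\cdot e_3)\xi$. Since $\delta e_3\perp e_3$, this means
\[
\delta e_3=(1-e_2\cdot e_3)\,E_3Y(t_3)^{-1}\xi .
\]
In the same way, a variation $\xi$ of $\nabla s_5$ gives $\delta e_4=(1-e_4\cdot e_5)E_4Y(t_5)^{-1}\xi$. The frames $E_3$ and $E_4$ agree modulo $e_3-e_4$, and this vector is transverse to the range of $E_3$. Take $\xi=(1,1)$. The vectors $Y(t_j)^{-1}\xi=(\mu^{-t_j},\mu^{t_j})$, $j=3,5$, are independent. Hence so are $e_3-e_4$, $\delta e_3$ and $\delta e_4$.

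\emph{The exact solution.} Let $b_1=a_1+a_2$ and $b_2=a_1-a_2$. By the implicit function theorem, (\ref{system}) expresses $(s_4,\partial_{b_1}s_3,\partial_{b_1}s_5)$ as an analytic function of $(b,w,s_3,s_5,\partial_{b_2}s_3,\partial_{b_2}s_5)$. The Cauchy--Kovalevskaya theorem gives a solution, analytic in $(a,w)$ near $(0,0)$, with $s_3=s_3^0$ and $s_5=s_5^0$ on $\{b_1=0\}$.

For $w=0$, the 2-jets of $s_3,s_5$ at $0$ are determined by the Cauchy data, the equation and its first derivatives. They are therefore those of $s_3^0,s_5^0$. Consequently $X_j=X_j^0+O(|a|^2)$ for all $j$, and (\ref{mirror}) gives the second fundamental forms.
\end{proof}

We write $X_j^+=X_j$ and $B_+=B$. The second hexagon carries the beams $X_j^-(a,t)=\iota X_j(-a,t)$, the mirrors $\iota\Sigma_j$ and the map $B_-(a)=-B(-a)$. Note that $X_0^-=X_0^+$. We have
\[
\mathcal R_\pm:=\{(1-\tfrac2\mu)w<\pm a_1<w,\ |a_2|<w\},\qquad
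B_\pm(\mathcal R_\pm)=\{|a_1|<w,\ (1-\tfrac2\mu)w<\pm a_2<w\}.
\]
For $\mu=2$, the pair $B_\pm$ is the baker's map of the square $(-w,w)^2$. For $\mu>2$, it is a linear horseshoe.

\subsection{The obstacles.}
Fix a smooth even function $\psi$ with $\psi(u)=|u|$ for $|u|\geq1$ and $\psi''>0$ on $(-1,1)$. Set
\[
m_\delta(u,v)=\tfrac12\big(u+v+\delta\psi((u-v)/\delta)\big),\qquad m_0=\max .
\]
This function is convex and nondecreasing in each variable, and it equals $\max(u,v)$ when $|u-v|\geq\delta$.

Let $d_j$ be the signed distance to $\Sigma_j$, increasing in the direction $\nu_j$, and let $f_j=d_j+d_j^2$. Then $D^2f_j\geq c>0$ near $V_j$. To each vertex $V$ we attach a function $f$. For $2\leq j\leq5$, we take $f=f_j$ at $V_j$ and $f=f_j\circ\iota$ at $\iota V_j$. At $V_1$ and $V_6=V_0$, we take
\[
f=m_\delta(f_+,f_-),\qquad f_+=f_j,\quad f_-=f_j\circ\iota,\quad \delta=c_0(1-\tfrac2\mu)w\qquad(j=1,6).
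\]
The obstacle at $V$ is
\[
\Ob_V=\{X\in B(V,2r):F(X)<0\},\qquad F=m_w(f,b),\qquad b(X)=\frac{|X-V|^2-r^2}{2r},\qquad r=C_0w .
\]
Here $c_0$ is a small constant and $C_0$ a large one. The function $F$ is convex, and it is negative at $V-r\bar\nu/2$, where $\bar\nu$ is the normalized sum of the active normals at $V$. Since $F\geq b$, $\Ob_V$ is a convex body contained in $B(V,r)$. By Lemma \ref{Lem_hex}, the no-eclipse condition holds for small $w$.

If $\mu>2$, all the obstacles are smooth. If $\mu=2$, the obstacles at $V_0$ and $V_1$ are the intersections of the two smooth bodies $\{m_w(f_\pm,b)<0\}$, and the other ones are smooth. In this case we call \emph{edge} the part of the boundary where $f_+=f_-$.

\begin{lem}\label{Lem_faces}
For $a\in\mathcal R_\pm$ (and for $a\in\overline{\mathcal R}_\pm$ if $\mu>2$), the boundary of $\Omega$ coincides with the corresponding mirror near each of the six reflection points of the ray $a$. The segments of the beams $X_j^\pm$ between these points form a billiard ray in $\Omega$.
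\end{lem}

\begin{proof}
By symmetry we may take the sign $+$. The reflection points are within $Cw$ of the vertices. If $C_0$ is large, then $b\leq-2w$ there, so $F=f$ near those where $f$ vanishes. This settles $j=2,\dots,5$.

At $V_1$, (\ref{even}) gives $f_-(x,y,z)=f_+(-x,y,z)$, and $\nu_1$ has a positive $x$ component. So $f_+-f_-$ is a positive multiple of $x$, bounded below by $cx$ when $x>0$. At the reflection point, $x\geq ca_1>0$. If $c_0$ is small, we get $f_+-f_->\delta$, and so $f=f_+$ nearby. At $V_6$ the argument is the same, with $y$ and $(Ba)_2$ in place of $x$ and $a_1$. By convexity and the no-eclipse condition, the segments meet the obstacles only at their ends.
\end{proof}

\begin{lem}\label{Lem_curv}
For small $w$, the following holds on $\partial\Ob_V$, away from the edges.
\begin{enumerate}
\item[(i)] $\II\geq c$.
\item[(ii)] If the normal is within $O(w)$ of $\nu_j$, where $V=V_j$, then $\II\geq\II_j-o(1)$ as $w\to0$. The same holds on the second hexagon.
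\item[(iii)] If the normal stays at a fixed distance from the active normals, then one principal curvature is at least $c/w$.
\end{enumerate}
\end{lem}

\begin{proof}
We treat a vertex with two faces. For the others, take $p_-=0$ below. There are $p_0,p_\pm\geq0$ with sum $1$ such that $\nabla F=p_0\nabla b+p_+\nabla f_++p_-\nabla f_-$ and
\[
D^2F\geq\frac{p_0}{r}+p_+D^2f_++p_-D^2f_-+\frac{1-p_0}{2\delta}\,\psi''\Big(\frac{f_+-f_-}{\delta}\Big)(\nabla f_+-\nabla f_-)^{\otimes2}.
\]
The last term is absent if $\delta=0$. Also $|\nabla F|\leq1+O(w)$, and $\nabla f_\pm=\nu_\pm+O(w)$, where $\nu_\pm$ are the two active normals, which are independent. This gives (i).

In (ii), say that the normal is close to $\nu_+$. If $p_0\geq w^{1/2}$, the first term is large. Otherwise $p_-=O(w^{1/2})$, and the second term gives the bound.

In (iii), either $p_0\geq c$ and the first term suffices, or $p_0$ is small and both $p_\pm\geq c$. The latter requires $\delta>0$ and implies $\psi''\geq c$. The normal is then close to a positive combination of $\nu_+$ and $\nu_-$, so $\nu_+-\nu_-$ has a tangential component of size at least $c$. We conclude since $\delta\leq w$.
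\end{proof}

The proof of (i) also shows that the bodies $\{m_w(f_\pm,b)<0\}$ are strictly convex.

\subsection{Classical estimates.}
A \emph{word} $\q=(q_0,\dots,q_n)$ is a sequence of vertices with $q_i\neq q_{i+1}$. It is \emph{regular} if all its turns are regular. A regular word goes around the hexagons in a constant direction, choosing one of the two at each round. We consider rays which visit the obstacles in the order $\q$ and avoid the edges. At each intermediate reflection, the normal is within $O(w)$ of the bisector of the turn.

There is at most one such ray with given end points. Indeed, a ray is a critical point of the length on the product of the closed obstacles, and the length is convex, so the ray is a minimizer. The midpoint of two distinct minimizers would be a minimizer with a vertex inside an obstacle. The path would be straight at this vertex, contrary to the no-eclipse condition. In the same way, for smooth obstacles, each cyclic word corresponds to exactly one periodic ray.

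Along a flight of length $d$, the curvature $Q\geq0$ of a wave front becomes $Q(1+dQ)^{-1}$, and its area is multiplied by $\det(1+dQ)$. At a reflection, $Q$ increases according to (\ref{mirror}). These operations are monotone in $Q$ and in $\II$. Let $J(\q)$ be the infimum of the total area factor, over all rays with itinerary $\q$ and all initial curvatures $Q\geq0$. Let $\bar\tau(\q)$ be the largest length of a polygon with vertices in the balls $B(q_i,2r)$. We set
\[
\gamma_s=\log(\mu^{2s}/2).
\]

\begin{lem}\label{Lem_sum}
Let $s\in\{\frac12,1\}$ and $0<\eta<\gamma_s$. If $w$ is small enough, then
\[
\sum_{\q}J(\q)^{-s}e^{(\gamma_s-\eta)\bar\tau(\q)}<\infty .
\]
\end{lem}

\begin{proof}
First consider the limit $w=0$, with the mirrors $\II_j$, along a regular word. In the frames $E_j$, the evolution of the front splits into two scalar equations of period $1$, solved by $y_1$ and $y_2$. Both have Floquet multipliers $\mu^{\pm1}$. The solution with $y=1$ and $y'=0$ at a given vertex is nondecreasing, so it is not the decaying Floquet solution. The area factor over $6m$ flights is therefore at least $c\mu^{2m}$.

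Fix $m$ with $c\mu^{2m}\geq2(\mu^2e^{-\eta/2})^m$. By monotonicity and Lemma \ref{Lem_curv}(ii), for small $w$, any $6m$ consecutive flights of a regular word multiply the area by at least $(\mu^2e^{-\eta/2})^m$. So a regular word with $n$ flights satisfies
\[
J\geq c_\eta(\mu^2e^{-\eta/2})^{n/6},\qquad \bar\tau\leq n/6+Cwn+C .
\]
There are $O(2^{n/6})$ such words. The sum restricted to regular words is thus bounded by a constant $C_\eta$, uniformly for small $w$.

Cut a general word at its $k$ irregular turns, into $k+1$ regular words. By Lemmas \ref{Lem_hex} and \ref{Lem_curv}(iii), the flight which follows an irregular turn multiplies the area by at least $c/w$. The whole sum is therefore at most $\sum_kC_\eta^{k+1}(Cw^s)^k$, after increasing $C_\eta$. This is finite for small $w$.
\end{proof}

\section{Proof of Theorem \ref{Thm2}}\label{S3}

We take $\mu=2$, so that $\gamma_1=\log2>1/2$. We fix $w$ so small that Lemma \ref{Lem_sum} holds with $s=1$ and $\gamma_1-\eta=1/2$.

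\subsection{Escape of the rays.}
The rays which meet an edge or are tangent to an obstacle form a null set. A ray which stays in $B(0,R)$ up to a large time $t$ has a first reflection before time $2R$. It then follows a word $\q$ with $\bar\tau(\q)\geq t-4R$.

Fix $\q$ and the first reflection point. The map from the outgoing direction to the last reflection point is injective, by the uniqueness noted above. Its Jacobian is at least $cJ(\q)$. These directions therefore have measure at most $C/J(\q)$. By invariance of the Liouville measure and Lemma \ref{Lem_sum}, the total measure is at most
\[
C_R\sum_{\bar\tau(\q)\geq t-4R}J(\q)^{-1}=O(e^{-t/2}).
\]

\subsection{The quasimodes.}
For each beam $X_j^\pm$, let $\varphi_j^\pm$ be its eikonal and let $A_j^\pm=|\det\partial_{(a,t)}X_j^\pm|^{-1/2}$. We regard $A_j^\pm$, $a$ and $t$ as functions on the tube swept by the beam. Dropping the indices, $\operatorname{div}(A^2\nabla\varphi)=0$, so for any function $g(a,t)$,
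\begin{equation}\label{wkb}
(\Delta+\lambda^2)(e^{i\lambda\varphi}Ag)=e^{i\lambda\varphi}\big(2i\lambda A\,\partial_tg+\Delta(Ag)\big).
\end{equation}
On a mirror, the incoming and outgoing beams have the same $a$ and the same $\varphi$. By (\ref{mirror}), they also have the same $A$.

Let $\sigma=\lambda^{-1/2}$. Choose $g_\pm\in C_c^\infty(\mathcal R_\pm)$ equal to $1$ at distance more than $\sigma$ from $\partial\mathcal R_\pm$, with $\partial^\beta g_\pm=O(\sigma^{-|\beta|})$. Set
\[
g_{\rm out}=g_++g_-,\qquad g_{\rm in}=g_+\circ B_+^{-1}+g_-\circ B_-^{-1}.
\]
Since $\mu=2$, \emph{both functions equal the indicator function of the square $(-w,w)^2$ outside a set of area $O(\sigma)$}. Let $\zeta(t)$ be a smooth function equal to $0$ for $t\leq t_1/3$ and to $1$ for $t\geq2t_1/3$. On the tube of $X_0$ between the obstacles at $V_0$ and $V_1$, set
\[
v_0=e^{i\lambda\varphi_0}A_0\big((1-\zeta)g_{\rm in}+\zeta g_{\rm out}\big).
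\]
For $1\leq j\leq5$, on the tube of $X_j^\pm$ between its two mirrors, set
\[
v_j^\pm=(-1)^je^{i\lambda\varphi_j^\pm}A_j^\pm g_\pm .
\]
We extend these functions by zero and call $v$ their sum. By Lemma \ref{Lem_faces}, each of them is smooth in $\overline\Omega$ and vanishes near the edges.

Let us check the boundary condition. On $\Sigma_1,\dots,\Sigma_5$ and their images by $\iota$, two consecutive terms cancel. On $\Sigma_6$, by (\ref{exact}), the point of $X_5^+$ with coordinates $(a,t)$ is the point of $X_0$ with coordinates $(Ba,t-1)$. At this point $g_{\rm in}(Ba)=g_+(a)$, and $A_0=A_5^+$ because $\det dB=1$. Hence $v_0=-e^{-i\lambda}v_5^+$ there, and the same holds on $\iota\Sigma_6$. So $v$ vanishes on $\partial\Omega$ when $\lambda\in2\pi\N$.

Only $v_0$ is present in the middle of the side $V_0V_1$, so $\|v\|\geq c$. In (\ref{wkb}), $\partial_tg$ is bounded, and it is supported, like the derivatives of $g$ in $a$, in a set of volume $O(\sigma)$. Therefore
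\[
\|(\Delta+\lambda^2)v\|\leq C\big(\lambda\sigma^{1/2}+\sigma^{-3/2}\big)=2C\lambda^{3/4}.
\]
This proves (\ref{quasimode}) with $v_\lambda=v/\|v\|$. As $v_\lambda$ has compact support, the identity $v_\lambda=R(\lambda)(-\Delta-\lambda^2)v_\lambda$ follows by continuation from the upper half-plane. It gives the lower bound on the resolvent. \qed

\section{Proof of Theorem \ref{Thm3}}\label{S4}

We take $\mu=2e^\alpha$, so that $\gamma_{1/2}=\alpha$ and $\gamma_1=2\alpha+\log2$. Let $\eta=\varepsilon/(16N_0)$, where $N_0\geq1$ is the absolute constant of Proposition \ref{Prop_trace} below. We fix $w$ small enough for Lemma \ref{Lem_sum} and Proposition \ref{Prop_trace}.

The regular periodic rays have integer lengths, so they contribute in phase to a trace. We shall deform the obstacles slightly, so that the other rays cannot cancel this contribution.

\subsection{A deformation of the obstacles.}
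For each vertex $V$, let $\beta_V\in C^\infty(\mathbb S^2;[0,1])$ vanish near the active normals and equal $1$ near the bisectors of the irregular turns. It exists by Lemma \ref{Lem_hex}, and it is chosen before $w$. We add $\theta\beta_V$ to the support function of $\Ob_V$, with $0\leq\theta\leq\theta_0$. If $\theta_0=\theta_0(w)$ is small, the obstacles remain smooth and strictly convex, and the faces used in Lemma \ref{Lem_faces} do not move. Lemma \ref{Lem_curv} persists. So Lemma \ref{Lem_sum} holds when the infimum defining $J(\q)$ is also taken over $\theta$.

A \emph{cyclic word} of length $n=n(\q)$ is a word with $q_n=q_0$. It is regular if all its $n$ turns are regular, including the one at $q_0$. Let $\tau_\q$ be the length of its periodic ray, and $W_\q=|\det(I-\mathcal P_\q)|^{-1/2}$.

\begin{lem}\label{Lem_periodic}
The following holds uniformly in $\theta$.
\begin{enumerate}
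\item[(i)] $W_\q\leq CJ(\q)^{-1/2}$.
\item[(ii)] The length of a regular cyclic word is a multiple of $6$. There are $12\cdot2^m$ of them of length $6m$, and they satisfy $\tau_\q=m$ and $W_\q=(\mu^m-2+\mu^{-m})^{-1}$.
\item[(iii)] For an irregular cyclic word, $d\tau_\q/d\theta\leq-c<0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The unstable space of a periodic ray is a periodic wave front, with $Q\geq c$ after each reflection. The corresponding eigenvalues $\Lambda_1,\Lambda_2$ of $\mathcal P_\q$ satisfy $|\Lambda_i|\geq1+c$ and $|\Lambda_1\Lambda_2|\geq J(\q)$. The other two eigenvalues are their inverses.

(ii) We choose a direction, a starting position and $m$ signs. Consider the forward direction; the other is its time reversal. The corresponding composition of the maps $B_\pm$ has a fixed point whose orbit lies in the rectangles $\overline{\mathcal R}_\pm$ given by the signs. By Lemma \ref{Lem_faces} and (\ref{exact}), it gives a periodic ray of length $m$, which is the ray of $\q$ by uniqueness. The Poincar\'e map preserves the Lagrangian plane tangent to the beam, and acts on it by $\diag(\mu^m,\mu^{-m})$. Since it is symplectic, its eigenvalues are $\mu^{\pm m}$, each one double.

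(iii) The normal velocity of the boundary at the point with normal $\nu$ is $\beta_V(\nu)$. By the first variation formula, $d\tau_\q/d\theta=-\sum|e_{\rm out}-e_{\rm in}|\,\beta_V(\nu)$, where the sum runs over the reflections. At an irregular turn, $\beta_V(\nu)=1$.
\end{proof}

By (ii), $P(s)\geq-\gamma_s$. By (i) and Lemma \ref{Lem_sum}, $P(s)\leq-\gamma_s+\eta$ for $s=\frac12,1$. Together with Theorem \ref{Thm1}, this gives all the inequalities of Theorem \ref{Thm3}, except for the upper bound on $\gess$. We set $\Lambda_m=e^{16\eta m}$.

\begin{lem}\label{Lem_BC}
For almost every $\theta\in[0,\theta_0]$ and all $m\geq m_0(\theta)$,
\[
Z_m(\theta):=\sum_{\q\ \mathrm{irregular},\ |\tau_\q-m|\leq\Lambda_m^{-1/4}}W_\q\ \leq\ e^{-(\alpha+\eta)m}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{Lem_periodic}(iii), a given word contributes only for $\theta$ in a set of measure $O(\Lambda_m^{-1/4})$. It must also satisfy $\bar\tau(\q)\geq m-1$. By Lemmas \ref{Lem_periodic}(i) and \ref{Lem_sum},
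\[
\int_0^{\theta_0}Z_m(\theta)\,d\theta\leq C\Lambda_m^{-1/4}e^{-(\alpha-\eta)m}=Ce^{-(\alpha+3\eta)m}.
\]
Hence $\sum_me^{(\alpha+\eta)m}Z_m(\theta)$ is finite almost everywhere.
\end{proof}

From now on, we fix such a $\theta$.

\subsection{The determinant.}
The following expansion is proved in Appendix \ref{App}.

\begin{prop}\label{Prop_trace}
For small $w$, there are $A>0$ and a function $D(\lambda)$ with the following properties.
\begin{enumerate}
\item[(i)] For every $M$, $D$ is holomorphic in $\{|\im\lambda|\leq M,\ \re\lambda\geq\lambda_M\}$ for some $\lambda_M$. In this region its zeros are resonances, and $\log|D(\lambda)|\leq C_M|\lambda|^{N_0}$, where $N_0$ is an absolute constant.
\item[(ii)] For $\lambda=k+iA$ with $k\to+\infty$, and for every $N$, a continuous branch of $\log D$ satisfies
\begin{equation}\label{expansion}
\log D(\lambda)=-\sum_{\q\ \mathrm{cyclic}}\frac{(-1)^{n(\q)}}{n(\q)}W_\q e^{i\lambda\tau_\q}\Big(1+\sum_{1\leq p<N}c_{\q,p}k^{-p}\Big)+O(k^{-N}).
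\end{equation}
Here $|c_{\q,p}|\leq C_p\,n(\q)^{C_p}$, and $\sum_\q n(\q)^CW_\q e^{-A\tau_\q}<\infty$ for every $C$.
\end{enumerate}
\end{prop}

\subsection{End of proof.}
Let $0<\gamma'<\gamma<\gess$. We must show that $\gamma'\leq\alpha+\varepsilon$.

The function $D$ has no zero in $\{-\gamma<\im\lambda<2A+\gamma\}$ when $\re\lambda$ is large, so $\log D$ extends holomorphically to this region. It is bounded on the line $\im\lambda=A$, by (\ref{expansion}). The Borel--Carath\'eodory inequality, on discs centered on this line, gives
\[
|\log D(\lambda)|\leq C|\lambda|^{N_0},\qquad-\gamma'\leq\im\lambda\leq A .
\]
Write $\Lambda=\Lambda_m$ and consider
\[
I_m=\int_{\Lambda/2+iA}^{3\Lambda/2+iA}e^{-(\lambda-\Lambda)^2/\Lambda}\,e^{-i\lambda m}\log D(\lambda)\,d\lambda .
\]
We move the contour to $\im\lambda=-\gamma'$. The vertical sides contribute $O(e^{-\Lambda/5})$, and we obtain
\begin{equation}\label{upper}
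|I_m|\leq C\Lambda^{N_0+1/2}e^{-\gamma'm}.
\end{equation}

We now compute $I_m$ from (\ref{expansion}). The factors $e^{Am}$ and $e^{\alpha m}$ are fixed powers of $\Lambda$. So if $N$ is large, the remainder contributes $O(e^{-2\alpha m})$. The sum splits into three parts.
\begin{itemize}
\item For the words with $|\tau_\q-m|>\Lambda^{-1/4}$, each integration by parts in $k$ gains a factor $\Lambda^{-1/4}$. Their total contribution is $O(\Lambda^{-\infty})$.
\item The remaining words have $n(\q)=O(m)$, so the bracket in (\ref{expansion}) is $1+o(1)$ for them. By Lemma \ref{Lem_BC}, the irregular ones contribute $O(\Lambda^{1/2}e^{-(\alpha+\eta)m})$.
\item The remaining regular words are those of length $6m$. For them, $\tau_\q=m$ and $(-1)^{n(\q)}=1$. By Lemma \ref{Lem_periodic}(ii), they contribute
\[
-(1+o(1))\sqrt{\pi\Lambda}\ \frac{12\cdot2^m}{6m\,(\mu^m-2+\mu^{-m})}=-(1+o(1))\sqrt{\pi\Lambda}\ \frac{2e^{-\alpha m}}{m}.
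\]
\end{itemize}
Thus $|I_m|\geq\Lambda^{1/2}e^{-\alpha m}/m$ for large $m$. Comparing with (\ref{upper}) and letting $m\to\infty$, we find $\gamma'\leq\alpha+16N_0\eta=\alpha+\varepsilon$. \qed

\section{Application to the local energy decay for the wave equation}\label{S5}

We prove Theorem \ref{Thm4}. Let $v=v_\lambda$ be as in (\ref{quasimode}). Let $\chi\in C_c^\infty(B(0,R))$ equal one near the obstacles and on the supports of the $v_\lambda$. We first regularize $v$, by setting
\[
u_0=\chi\,g(H)v,\qquad g(E)=\Big(\frac{2\lambda^2}{\lambda^2+E^2}\Big)^{l+1}.
\]
Since $\chi$ is constant near the boundary, it acts continuously on $\Dom(H^{l+1})$. Hence $\|u_0\|_{\Dom(H^{l+1})}\leq C\lambda^{l+1}$. We also have $(1+E)|g(E)-1|\leq C\lambda^{-1}|E^2-\lambda^2|$ for $E\geq0$. With (\ref{quasimode}), this gives $\|u_0-v\|_{H^1}\leq C\lambda^{-1/4}$.

The difference $u(t)-\cos(t\lambda)v$ solves the wave equation with data $(u_0-v,0)$, and with a source of norm $O(\lambda^{3/4})$. Its energy at time $t\geq1$ is therefore $O(t^2\lambda^{3/2})$. On the other hand, $\cos(t\lambda)v$ is supported in $B(0,R)$, and its energy is
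\[
\cos^2(t\lambda)\|\nabla v\|^2+\lambda^2\sin^2(t\lambda)=\lambda^2(1+o(1)).
\]
Choose $\lambda\in2\pi\N$ between $C_1t^4$ and $2C_1t^4$, with $C_1$ large. The local energy of $u(t)$ is then at least $\lambda^2/4$, and
\[
\lambda^2/4\ \geq\ c\lambda^{-2l}\|u_0\|^2_{\Dom(H^{l+1})}\ \geq\ c'\,t^{-8l}\|u_0\|^2_{\Dom(H^{l+1})}.
\]
This concludes the proof. \qed

\appendix

\section{Tools of semiclassical analysis}\label{App}

We prove Proposition \ref{Prop_trace}. The obstacles are now fixed, smooth and strictly convex. We write $k=\re\lambda$.

\subsection{One convex obstacle.}
Let $\mathcal N(\lambda)$ be the outgoing Dirichlet-to-Neumann map of a single smooth strictly convex obstacle. For $|\im\lambda|\leq M$ and $k$ large, we use two classical facts.
\begin{enumerate}
\item[(a)] $\mathcal N(\lambda)$ is holomorphic, with norm $O(k^{p+4})$ from $H^{p+2}$ to $H^p$. This follows from the nontrapping resolvent estimate (\cite{DZ}, Theorem 4.43) and elliptic regularity.
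\item[(b)] With $h=1/k$, $\mathcal N(\lambda)$ does not increase the semiclassical wave front set. On data microlocalized in the hyperbolic region, it is given by the outgoing WKB solution, modulo $O(h^\infty)$. See \cite{MT85} and, for complex $\lambda$, \cite[Appendix II]{Ge88}, \cite[Appendix]{SV95} and \cite[Section 6]{NSZ14}.
\end{enumerate}
Let $G_0(X,Y)=e^{i\lambda|X-Y|}/(4\pi|X-Y|)$. For distinct vertices $V,V'$, define
\begin{equation}\label{kernel}
K_{VV'}(X,Y)=-\big(\partial_\nu-\mathcal N_V(\lambda)\big)G_0(\cdot,Y)(X),\qquad X\in\partial\Ob_V,\ Y\in\partial\Ob_{V'} .
\end{equation}
By (b), the wave front set of $K_{VV'}(\cdot,Y)$ lies in the graph of $d_X|X-Y|$. On compact subsets of the shadow, the incident wave is itself outgoing, and the kernel is $O(k^{-\infty})$. On compact subsets of the illuminated region, we have the Kirchhoff approximation
\begin{equation}\label{kirchhoff}
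K_{VV'}(X,Y)=\frac{i\lambda}{2\pi}\,\frac{\cos\phi}{|X-Y|}\,e^{i\lambda|X-Y|}\big(1+O(k^{-1})\big).
\end{equation}
Here $\phi$ is the angle of incidence at $X$, and the last factor is a classical symbol.

\subsection{Reduction to the boundary.}
Let $\mathcal K(\lambda)$ be the operator on $\bigoplus_VL^2(\partial\Ob_V)$ with blocks $K_{VV'}$ and zero diagonal. We set $D(\lambda)=\det(I-\mathcal K(\lambda))$. The kernels are smooth. By (a), the trace norm of $\mathcal K$ is $O(k^{N_0})$ for an absolute $N_0$, which gives the bound on $D$.

Suppose that $\mathcal K\sigma=\sigma$ with $\sigma\neq0$, and let $u=\sum_Vu_V$, where $u_V=-\int_{\partial\Ob_V}G_0(\cdot,Y)\sigma_V(Y)\,dY$. The equation says that $\sigma_V$ is the normal derivative of the total field created by $\Ob_V$ alone from the incident wave $\sum_{V'\neq V}u_{V'}$. By Green's formula, the corresponding scattered field is $u_V$. So $u$ is an outgoing solution with $u=0$ and $\partial_\nu u=\sigma$ on $\partial\Omega$, and $\lambda$ is a resonance (\cite{DZ}, Theorem 4.9). This proves (i).

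\subsection{Localization near the reflection points.}
Let $\lambda=k+iA$. For a turn $(V',V,V'')$, let $\chi$ be a cutoff on $\partial\Ob_V$ to the points whose normal is close to the bisector, in a sense independent of $w$. For small $w$, these points are illuminated from $\Ob_{V'}$ and from $\Ob_{V''}$. We claim that
\begin{equation}\label{localize}
K_{V''V}(1-\chi)K_{VV'}=O(k^{-\infty})\quad\text{in trace norm}.
\end{equation}
By (\ref{kernel}) and (a), it is enough to estimate $\int G_0(Z,X)(1-\chi(X))K_{VV'}(X,Y)\,dX$ and its derivatives in $Z$, for $Z$ near $\Ob_{V''}$. Only the critical points of $X\mapsto|Z-X|+|X-Y|$ can contribute. By the no-eclipse condition, the normal at such a point is within $O(w)$ of the bisector or of its opposite. Near the first point $\chi=1$, and the second one is in the shadow. This proves (\ref{localize}).

Fix a word, and denote its blocks by $K_1,\dots,K_n$ and its cutoffs by $\chi_i$. Between two cutoffs, $K_i$ is an oscillatory integral operator of the form (\ref{kirchhoff}), whose phase has a nondegenerate mixed Hessian. By H\"ormander's $L^2$ estimate, its norm is at most $C(1+A)^Ce^{-cA}$ for large $k$. We choose $A$ so that this is less than $\kappa=1/100$. We have
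\[
K_n\cdots K_1-K_n\chi_{n-1}K_{n-1}\cdots\chi_1K_1=\sum_{i=1}^{n-1}K_n\cdots K_{i+2}\,\big[K_{i+1}(1-\chi_i)K_i\big]\,\chi_{i-1}K_{i-1}\cdots\chi_1K_1 .
\]
By (\ref{localize}) and induction on $n$, we get $\|K_n\cdots K_1\|\leq Ck^C(2\kappa)^n$ for all $n$, when $k$ is large. It follows that the right side is $O(k^{-\infty})(2\kappa)^n$ in trace norm. For a cyclic word, we insert the last cutoff by cyclicity of the trace. There are at most $10^n$ cyclic words of length $n$, so the series $-\sum_n\tr\mathcal K^n/n$ converges and
\begin{equation}\label{series}
\log D(\lambda)=-\sum_{\q\ \mathrm{cyclic}}\frac1{n(\q)}\tr(\chi_nK_n\cdots\chi_1K_1)+O(k^{-\infty}).
\end{equation}

\subsection{Stationary phase along a word.}
We integrate one reflection at a time, as in \cite{AN07} and \cite{NZ09}. All constants below are independent of the word.

We write the part of the $i$-th obstacle which faces the bisector as a graph $X_i(x_i)$, over a convex subset of the plane orthogonal to the bisector. The phase is $\Phi=\sum_i|X_i(x_i)-X_{i-1}(x_{i-1})|$. It is a convex function of the points $X_i$. Its gradient in $X_i$ is close to a negative multiple of the bisector, and $X_i$ is uniformly concave in the direction of the bisector. So the Hessian of $\Phi$ in the intermediate variables is at least $c>0$. The same is true in all the variables if we set $x_n=x_0$.

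For fixed end points, $\Phi$ thus has a single critical point. It is the billiard ray, and the cutoffs equal one near its intermediate reflection points. The Hessian $\mathcal H$ at this point is block tridiagonal with $c\leq\mathcal H\leq C$. The series $\mathcal H^{-1}=C^{-1}\sum_p(1-\mathcal H/C)^p$ shows that the entries of $\mathcal H^{-1}$ decay exponentially away from the diagonal. So $\mathcal H^{-1}$ is uniformly bounded on $\ell^\infty$. Differentiating the critical point equations, we see that the reflection points have uniformly bounded derivatives of all orders with respect to the end points. The same holds for the derivatives of the critical value $\Phi_i(x,z)$ with end points $x_0=z$ and $x_i=x$.

We apply the stationary phase theorem (\cite{Ho}, Theorem 7.7.5) successively in $x_1,x_2,\dots$. For $z$ in the support of $\chi_0=\chi_n$, the kernel of $\chi_iK_i\cdots\chi_1K_1$ takes the form
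\[
k\,e^{ik\Phi_i(x,z)}\sum_{p<N}k^{-p}b_{i,p}(x,z)+r_i(x,z),\qquad
b_{i+1,p}(x,z)=\sum_{p'\leq p}(L_{i,p'}b_{i,p-p'})(x_i(x,z),z).
\]
Here $x_i(x,z)$ is the critical point. The $L_{i,p'}$ are differential operators of order at most $2p'$, whose coefficients are uniformly bounded with all their derivatives. The operator $L_{i,0}$ is a multiplication by a function which contains the damping factor $e^{-A|X_{i+1}-X_i|}$. It is bounded by $\kappa$ if $A$ is large.

Unfolding the recursion, a derivative of order $d$ of $b_{i,p}$ is a sum of at most $Ci^{C}$ products of $i$ factors, with $C=C(p,d)$. In each product, all but $C$ of the factors are the undifferentiated factors of $b_{i,0}$, and the other ones are bounded. This has two consequences.

First, $\|b_{i,p}\|_{C^d}\leq Ci^C\kappa^i$. The error made at step $i$ is thus $O(i^C\kappa^ik^{2-N})$. Each later step multiplies its $L^2$ norm by at most $\kappa$, and the last one maps $L^2$ to $L^\infty$ with norm $O(k)$. Hence $r_n=O(n^C\kappa^nk^{3-N})$ pointwise.

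Second, along the periodic ray, the undifferentiated factors are bounded below. So $b_{n,p}$ and its derivatives are at most $Cn^C|b_{n,0}|$ there.

We set $x=z$ and apply stationary phase once more. Increasing $N$, we obtain
\[
\tr(\chi_nK_n\cdots\chi_1K_1)=c_\q e^{i\lambda\tau_\q}\Big(1+\sum_{1\leq p<N}c_{\q,p}k^{-p}\Big)+O(n^{C_N}\kappa^nk^{-N}),
\]
with $|c_{\q,p}|\leq C_pn^{C_p}$ and $|c_\q|e^{-A\tau_\q}\leq C\kappa^n$.

It remains to identify $c_\q$. Each integration has a positive Hessian and contributes a factor $2\pi i/\lambda$. With (\ref{kirchhoff}), this gives
\[
c_\q=(-1)^n(\det\mathcal H_\q)^{-1/2}\prod_i\frac{\cos\phi_i}{d_i}.
\]
Here $d_i$ are the lengths of the flights, and $\mathcal H_\q$ is the Hessian of the cyclic length in orthonormal coordinates. The mixed Hessian $\mathcal B_i$ of the $i$-th flight satisfies $|\det\mathcal B_i|=\cos\phi_{i-1}\cos\phi_i/d_i^2$. Hill's formula \cite{BT10} states that
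\[
|\det(I-\mathcal P_\q)|\,\prod_i|\det\mathcal B_i|=|\det\mathcal H_\q| .
\]
Therefore $c_\q=(-1)^nW_\q$. Inserting this in (\ref{series}) proves (ii). \qed

\end{document}
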